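# Routing permutations through shuffle-exchange networks with bounded congestion

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $S(n,L)$ be the shuffle-exchange network with $N=2^n$ inputs and $L$ stages of $2\times2$ switches. A routing of a permutation joins each input to its assigned output by a path, and its congestion is the largest number of these paths on one wire. Let $c(n,L)$ be the least congestion that can be achieved for every permutation.

The shuffle-exchange conjecture of Beneš states that $c(n,2n-1)=1$. We prove it up to a constant factor:
$$c(n,2n-1)\le C$$
for an absolute constant $C$. Indeed every permutation splits into $C$ parts, each of which can be routed on disjoint paths. The best earlier bound was $O(\log\log N)$. It follows that $c(n,L)=\Theta(2^{n-L/2})$ for $n\le L\le 2n-1$. The proof combines a two-way rounding of the permutation with a random routing process in which dummy traffic keeps the rate on all idle wires exactly equal.

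## 1 Introduction

We use the usual language of multistage networks, for which see [8]. All words are binary, and $w[i,j]$ denotes the letters of $w$ in positions $i$ through $j$. Throughout, $N=2^n$.

### 1.1 Background and main result

The network $S(n,L)$ has a *wire* $(i,y)$ for each level $0\le i\le L$ and each word $y$ of length $n$. It has a *switch* $(i,y)$ for each stage $1\le i\le L$ and each word $y$ of length $n-1$. This switch is entered by the wires $(i-1,0y)$, $(i-1,1y)$ and left by the wires $(i,y0)$, $(i,y1)$. The wires of levels $0$ and $L$ are the inputs and outputs, and a *route* is a path from an input to an output.

The *calls* of a permutation $\pi$ of $\{0,1\}^n$ are the pairs $(a,\pi(a))$. A routing chooses a route for each call, and its *congestion* is the largest number of chosen routes sharing a wire. For $L\ge n$, let $c(n,L)$ be the maximum over $\pi$ of the least possible congestion.

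A butterfly followed by its mirror image has $2n-1$ stages and routes every permutation with congestion $1$ [1]. Beneš [2] conjectured in 1975 that the same holds for $S(n,2n-1)$, in which the butterfly is followed by a second copy of itself. This network is also called the two-fold butterfly. The recursive argument for the mirror image does not apply to it.

One line of work keeps the congestion at $1$ and adds stages. Parker [11] showed that $3n$ stages suffice. Varma and Raghavendra [14] and Linial and Tarsi [9] reduced this to $3n-4$. The conjecture is known for $n\le4$, which gives $3n-5$. See Chojecki [4] for these references and for a disproof of the analogous conjecture for $k\times k$ switches with $k\ge3$.

A second line keeps $2n-1$ stages and relaxes the requirement on the routes. Bradley [3] studies disjoint routing when a set of inputs may be paired freely with a set of outputs. For a prescribed permutation, Valiant's random routing [13] gives congestion $O(\log N/\log\log N)$. Cole et al. [5] lowered this to $O(\log\log N)$ by letting each call choose between two random routes. To our knowledge this has remained the best bound, even when the whole permutation is known in advance. We remove the dependence on $N$.

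**Theorem 1.1.** *There is an absolute constant $C$ such that, for every $n$, the calls of any permutation can be divided into at most $C$ sets, each of which has pairwise wire-disjoint routes in $S(n,2n-1)$. In particular $c(n,2n-1)\le C$.*

**Corollary 1.2.** *For $n\le L\le 2n-1$ we have $2^{\lfloor n-L/2\rfloor}\le c(n,L)\le 4C\,2^{n-L/2}$.*

Thus the depth at which the congestion becomes bounded is $2n-O(1)$. We do not decide whether $C$ can be taken to be $1$.

Two ideas in the proof have precedents. Pippenger [12] counts idle paths by the second moment method in a network whose switches are set independently at random. Our moment formula imitates that model, although our switches are set to serve a worst-case permutation. Adding artificial events to equalize probabilities is a familiar device in the semi-random method [10].

### 1.2 Some notation

Until the proof of Corollary 1.2 we take $L=2n-1$, fix $\pi$, and assume that $n$ is large. A route is a word $w=axb$ of length $3n-1$, where $a$ is its input, $b$ is its output, and $x$ has $n-1$ letters. Its wire at level $i$ is $w[i+1,i+n]$, and its switch at stage $i$ is $w[i+1,i+n-1]$. These intervals of positions are the *windows* of the wire and the switch.

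Wires and switches are called *elements*. A wire at level $i$ has *depth* $i$, and a switch at stage $i$ has depth $i-\frac12$. A *segment* $\sigma$ is a part of a route that begins and ends with a wire, and $|\sigma|$ is its number of switches. We regard it as a word on the union of its windows.

Put $\ell=\lfloor n/100\rfloor$ and $h=10\ell$. A route consists of a *left arm* (levels $0$ to $h$), a *trunk* (levels $h$ to $L-h$), and a *right arm* (levels $L-h$ to $L$). For wires $e$ and $f$ at levels $h$ and $L-h$, let $\Omega(e,f)$ be the set of trunks from $e$ to $f$. Such a trunk is specified by the $n-1-2h$ *free letters* between the windows of $e$ and $f$.

The two *end zones* consist of the elements of depth less than $\ell$ and those of depth greater than $L-\ell$. The levels $n-\ell,\dots,n+\ell-1$ are *central*.

There are three constants, $K$, $\beta=2^{-k}$ and $T\le10^{-3}$, with $\kappa:=2\beta K\le\frac12$. A quantity is *negligible* if its absolute value is at most
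$$M\,N^{-c+c'(T+\kappa)},$$
where $c,c'>0$ are numerical constants and $M$ depends only on $K,\beta,T$. We write $X\approx Y$ if $X-Y$ is negligible. Negligibility is preserved by square roots, and by multiplication by a fixed power of $n$ or by $N^{O(T+\kappa)}$. We choose $K$ in Section 6, and only afterwards choose $T$ and $\beta$. Appendix 2 lists the remaining notation.

## 2 The idea of the construction, with an example

We lay wire-disjoint routes one at a time. A *state* is the set of routes laid so far. A wire is *idle* if it lies on none of them, and a segment is idle if all its wires are. A switch is *free* if no laid route passes through it, and *half-used* if exactly one does. For a segment $\sigma$ define
$$W(\sigma)=\begin{cases}2^{\text{number of half-used switches of }\sigma}&\text{if }\sigma\text{ is idle},\\0&\text{otherwise,}\end{cases}\qquad u(\sigma)=2^{-|\sigma|}W(\sigma).$$

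Every switch has equally many idle wires on its two sides. So we can walk forward from an idle wire, choosing uniformly among the idle continuations at each switch. Then $u(\sigma)$ is the probability that the walk from the first wire of $\sigma$ follows $\sigma$. It is also the corresponding probability for the backward walk from the last wire.

For example, let $n=2$ and lay the route $00000$. The call $(10,10)$ has the two routes $10010$ and $10110$. The first now contains a busy wire and has weight $0$. The second shares only its first switch with the laid route and has weight $2$. Their average weight is still $1$.

We want losses and doublings to balance in this way throughout the process. The real calls alone need not achieve this, since their routes are biased by $\pi$. We therefore add dummy routes so that every idle wire is taken at rate exactly $1$, and every passage through a free switch at rate exactly $\frac12$. There is room for these dummy routes if real calls avoid wires that are too much in demand.

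The exact rates let us compute the joint moments of up to six weights. These moments show that a call finds enough permitted routes, except with probability $N^{-\alpha}$ for a constant $\alpha>0$. A bounded number of runs then serves every call.

## 3 Tools for the general construction

### 3.1 A balanced division of the calls

We first divide the calls evenly with respect to inputs and outputs at once. This is a simple case of two-way rounding, as studied by Knuth [6].

**Lemma 3.1.** *The calls can be divided into $2^k$ classes so that, for $k\le j\le n$, each class has exactly $\beta2^j$ calls with any given $a[j+1,n]$, and exactly $\beta2^j$ calls with any given $b[1,n-j]$.*

*Proof.* Let the call $(a,b)$ be an edge joining $a[k+1,n]$ to $b[1,n-k]$. This gives a $2^k$-regular bipartite multigraph, which is a union of $2^k$ perfect matchings by König's theorem [7]. These classes have the property for $j=k$, and hence for larger $j$. ∎

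Fix one class $P$, and call the routes of its calls *$P$-routes*. Let $g$ be a wire at level $i$, where $h\le i\le n-1$, and put $d=n-1-i$. A $P$-route through $g$ is given by one of $\beta2^i$ calls together with the last $d$ letters of $x$. By this count and its mirror image, every trunk wire lies on exactly $\beta2^{n-1}$ $P$-routes.

A *side route at $g$* is a uniformly random $P$-route through $g$. For a segment through $g$, let $y$ be the $\ell$ letters preceding the window of $g$, read leftward, and let $z$ be the $\ell$ letters following that window.

**Corollary 3.2.** *A side route at $g$ has the following properties.*

(a) *The word $y$ and the first $\min(d,\ell)$ letters of $z$ are uniform and independent.*

(b) *For $j\le\ell$, the probability that $z$ begins with $j$ prescribed letters is at most $2^{(1-j)/2}$.*

(c) *The probability of having prescribed letters in $n-r$ given consecutive positions outside the window of $g$ is at most $2^{r-i}/\beta$.*

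*Proof.* Part (a) follows from Lemma 3.1 with $j=i-\ell$, and it gives (b) for $j\le d$. For $j>d$ we prescribe $d$ letters of $x$ and the first $j-d$ letters of $b$. The probability is then at most
$$2^{-d}\min(1,2^{n-j+d-i})=\min(2^{-d},2^{d+1-j})\le2^{(1-j)/2}.$$
In (c), suppose that $j$ of the positions belong to $x$. The others all belong to $a$ or all belong to $b$, so they leave at most $2^{r+j}$ calls. The probability is at most $2^{-j}2^{r+j}/(\beta2^i)$. ∎

### 3.2 Routes through two given elements

Let $\nu_0$ give mass $2^{-L}$ to every route. Let $\nu_1$ give mass $2^{1-n}$ to every $P$-route.

**Lemma 3.3.** (a) *If two routes have common switches at stages differing by less than $n$, they coincide between these switches.*

(b) *Let two elements have depths differing by at least $\ell/2$. The routes through both have $\nu_0$-mass $O(2^{-\ell/4})$. The same bound holds for $\nu_1$, unless the two elements lie in opposite end zones.*

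*Proof.* In (a), the union of the two windows is an interval containing all the windows between them.

In (b) we may replace a wire by a switch at one of its ends. So consider switches at stages $i<j$. They prescribe $n-1+\min(n-1,j-i)$ letters, which gives the bound for $\nu_0$.

If $j\le n$, they leave at most $2^i$ calls and prescribe $j-1$ letters of $x$. The $\nu_1$-mass is then at most $2^{i-j+1}$. The case $i\ge n$ is symmetric.

If $i<n<j$, put $j'=2n-j$. At most $2^{\min(i,j')}$ calls remain, and $\min(n-1,i+j'-2)$ letters of $x$ are prescribed. Since $\min(i,j')\le n-(j-i)/2$, the mass is at most
$$4\cdot2^{-(j-i)/2}+4\cdot2^{-\max(i,j')}.$$
Unless the original elements lie in opposite end zones, we have $\max(i,j')\ge\ell-1$. ∎

### 3.3 A weight on prefix trees

For $0<\theta\le1$ put
$$\psi_m(\theta)=\theta+2^{m-1}(1-\theta).$$
Given words $y_1,\dots,y_q$ of a common length, form the tree of their prefixes. Give the factor $\theta$ to each node with two children. Give the factor $\psi_m(\theta)$ to each node with one child that is a prefix of exactly $m$ of the words. Let $F(y_1,\dots,y_q)$ be the product of these factors. Since $\psi_1=1$, we have $F(y_1)=1$.

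**Lemma 3.4.** *If $y'$ is a uniformly random word of the same length, then*
$$\mathbb E\,F(y_1,\dots,y_q,y')=F(y_1,\dots,y_q).$$

*Proof.* Use induction on the length. If the root has two children, its factor is unchanged and we apply the hypothesis to the subtree entered by $y'$.

Otherwise, with probability $\frac12$ the word $y'$ follows the others. The root then has factor $\psi_{q+1}$, and the subtree keeps its mean value. With probability $\frac12$ it leaves them. The root then has factor $\theta$, and the new branch contributes $1$. Finally, $\frac12(\psi_{q+1}+\theta)=\psi_q$. ∎

## 4 The general construction

We define a continuous-time Markov chain on states. It starts from the empty state and runs until time $T$.

For a trunk wire $g$, let its *load* $\Lambda(g)$ be the average of $W$ over the $P$-routes through $g$. A trunk is *light* if all its wires have load at most $K$. Put
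$$Z(e,f)=\operatorname*{avg}_{\gamma\in\Omega(e,f)}W(\gamma)\,\mathbf 1[\gamma\text{ is light}],$$
and call $(e,f)$ *good* if $Z(e,f)\ge\frac12$.

**Construction of the routing process for $P$**

**1. [Real routes]** Each call of $P$ has an independent Poisson clock of rate $1$. When it rings, and the input and output of the call are both idle, do the following.

(a) Choose a left arm by the forward walk from the input. Independently choose a right arm by the backward walk from the output. Let $e$ and $f$ be their inner ends.

(b) *Reject* if $(e,f)$ is not good. Also reject if, for this $e$, the backward walk has probability greater than $1/n$ of giving a pair that is not good.

(c) Otherwise choose a light trunk in $\Omega(e,f)$ with probability proportional to $W$, and lay the resulting route.

Let $\lambda_1(\eta)$ be the rate at which this step lays the route $\eta$. For a segment $\sigma$, let $\lambda_1(\sigma)$ be the total rate of the routes containing it, and put $r(\sigma)=u(\sigma)-\lambda_1(\sigma)$.

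**2. [Dummy routes]** Lay each idle route $\eta$, with arms $\sigma,\sigma'$ and wires $g_0,\dots,g_L$, as a dummy at rate
$$\lambda_0(\eta)=r(\sigma)\,r(\sigma')\,\frac{\prod_{i=h+1}^{L-h}r(g_{i-1}g_i)}{\prod_{i=h}^{L-h}r(g_i)}.$$

Write $\lambda=\lambda_0+\lambda_1$, and extend $\lambda_0$ and $\lambda$ to segments in the same way as $\lambda_1$.

**Lemma 4.1.** *In every state the rates are well defined and nonnegative, and the following hold.*

(a) *$\lambda(\sigma)=u(\sigma)$ for every segment $\sigma$ with one or two wires.*

(b) *$\lambda_1(\eta)\le2W(\eta)\nu_1(\eta)$ and $\lambda_0(\eta)\le(1-\kappa)^{-L}W(\eta)\nu_0(\eta)$ for every route $\eta$.*

*Proof.* Step 1 chooses an arm $\sigma$ with probability $2^{-h}W(\sigma)$. It chooses a trunk $\gamma$ with probability at most $2W(\gamma)/2^{n-1-2h}$. This gives the bound on $\lambda_1(\eta)$.

A trunk wire of load greater than $K$ has no real traffic. Any other trunk wire $g$ has
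$$\lambda_1(g)\le2\cdot2^{1-n}\cdot\beta2^{n-1}K=\kappa.$$
Hence $r(g)\ge1-\kappa$ for idle trunk wires. An idle two-wire segment has $u\ge\frac12\ge\kappa$, so $r\ge0$ on such segments in the trunk. Also $r\ge0$ on arms, because only one call can choose a given arm. Thus $\lambda_0$ is well defined and nonnegative. Using $r\le u$ in its numerator completes (b).

Summing $u$ over the left arms ending at $e$ gives $u(e)$, and likewise for right arms. Summing $u(gg')$ over either wire gives the value of $u$ on the other. These identities also hold for $\lambda_1$, and hence for $r$.

We may therefore sum the formula for $\lambda_0$ from the two ends of the route. This gives $\lambda_0=r$, and so $\lambda=u$, on all arms and all two-wire trunk segments. Part (a) follows by summing once more. ∎

A real route often meets a fixed route in both end zones, for instance when they belong to the same call. We correct the weights for this effect.

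For routes $\gamma$ and $\eta$, put $A_\gamma(\eta)=-1$ if they share a wire of level at most $\ell$. Put $A_\gamma(\eta)=1$ if they share no such wire but share a switch in the first $\ell$ stages. Otherwise put $A_\gamma(\eta)=0$. Define $B_\gamma(\eta)$ in the same way at the output end. For an idle $P$-route $\gamma$ let
$$\delta_\gamma=\sum_\eta\lambda_1(\eta)A_\gamma(\eta)B_\gamma(\eta),$$
and let $\delta_\gamma=0$ when $\gamma$ is not idle. At time $t$ define
$$\widehat W(\gamma)=W(\gamma)\exp\Big(-\int_0^t\delta_\gamma\,ds\Big).$$
For segments within the trunk levels let $\widehat W=W$.

**Lemma 4.2.** *At every time $t\le T$ the following hold.*

(a) *$\mathbb E\,W(\sigma)^q\le N^{O(T)}$ for every segment $\sigma$ and $1\le q\le7$.*

(b) *$|\delta_\gamma|\le2$ for every $P$-route $\gamma$. Hence $\frac12W\le\widehat W\le2W$.*

*Proof.* By Lemma 3.3(a), a route sharing no wire with $\sigma$ shares at most two switches with it. So one step multiplies $W(\sigma)$ by at most $4$. Routes meeting a switch of $\sigma$ are laid at total rate at most $2L$. Therefore $\mathbb EW(\sigma)^q\le\exp(2\cdot4^qLT)$, which proves (a).

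For (b), the call of $\gamma$ contributes at most $1$ in absolute value. Consider the backward walk from the output of another call. Suppose it reaches a switch of $\gamma$ in the last $\ell$ stages. It first does so along a wire not on $\gamma$, so that switch is free. With probability $\frac12$ the walk then joins $\gamma$, giving $B_\gamma=-1$. Otherwise it leaves $\gamma$, and $B_\gamma=1$ by Lemma 3.3(a). Thus $B_\gamma$ has mean zero.

Now fix the left arm $\sigma$ of this other call. Step 1(b) either rejects all right arms, or rejects a set of probability at most $1/n$. So $\sigma$ contributes at most $u(\sigma)/n$ in absolute value, and only if it meets one of the first $\ell$ switches of $\gamma$. The sum of $u(\sigma)$ over these arms is at most $2\ell$. Hence $|\delta_\gamma|\le1+2\ell/n\le2$. ∎

## 5 The moment formula

Let $\Gamma$ be a family of at most six segments, each of which is a $P$-route or lies within the trunk levels. Its *body* is the set of elements of its members. Call $\Gamma$ *tame* if the following hold.

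1. No switch has all four of its wires in the body.
2. If a route contains two elements of the body whose depths differ by less than $\ell$, then all its elements between them are in the body.
3. No two routes of $\Gamma$ meet in an end zone. No $P$-route meets one of them in the left end zone and a different one in the right end zone.

A switch of the body is *plain* if two of its wires are in the body, and a *fork* if three are. Let $m(v)$ be the number of members passing through the switch $v$. Let $\chi$ be the number of wires of the body minus its number of switches. At time $t$ put $\theta=e^{-t}$ and
$$I(\Gamma)=\theta^{\chi}\prod_{v\text{ plain}}\psi_{m(v)}(\theta).$$

**Theorem 5.1.** *If $\Gamma$ is tame and $t\le T$, then at time $t$*
$$\mathbb E\prod_{\gamma\in\Gamma}\widehat W(\gamma)\approx I(\Gamma).$$

*Proof.* For $0\le s\le t$ let $\rho=e^{s-t}$. For a plain switch $v$, let $\varphi_v=\psi_{m(v)}(\rho)$ if $v$ is free at time $s$, and let $\varphi_v=2^{m(v)}$ otherwise. Define
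$$\Phi_s=\mathbf 1[\text{all wires of }\Gamma\text{ are idle}]\;\rho^\chi\prod_{v\text{ plain}}\varphi_v\;\exp\Big(-\int_0^s\sum_\gamma\delta_\gamma\Big),$$
where the sum is over the routes in $\Gamma$. Then $\Phi_0=I(\Gamma)$. A fork with three idle wires is free, so $\Phi_t=\prod_\gamma\widehat W(\gamma)$. It suffices to show that the derivative of $\mathbb E\Phi_s$ is negligible.

Suppose that $\Phi_s>0$. Between jumps, its logarithmic derivative is
$$\chi+\sum_{v\text{ plain, free}}\frac{\rho(1-2^{m(v)-1})}{\psi_{m(v)}(\rho)}-\sum_\gamma\delta_\gamma.\tag{1}$$

Let $\Delta(\eta)$ be the relative change of $\Phi_s$ when the idle route $\eta$ is laid. A *visit* of $\eta$ is a maximal run of its elements lying in the body. Give a visit the value $-1$ if it contains a wire. Any other visit is a single free plain switch $v$, and we give it the value $2^{m(v)}/\psi_{m(v)}(\rho)-1$. Let $\Delta^*(\eta)$ be the sum of these values. Then $\Delta=\Delta^*$ for routes with at most one visit.

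The number of visits containing a wire equals the number of body wires on $\eta$ minus the number of consecutive pairs of them. By Lemma 4.1(a), each body wire has rate $1$. The pairs at a switch have total rate $1$ at a fork or a half-used plain switch, and $\frac12$ at a free plain switch. A single-switch visit occurs at each free plain switch at rate $\frac12$. Hence
$$\sum_\eta\lambda(\eta)\Delta^*(\eta)=-\chi+\sum_{v\text{ plain, free}}\Big(\frac{2^{m(v)-1}}{\psi_{m(v)}(\rho)}-1\Big).\tag{2}$$
By the definition of $\psi_m$, the sum of (1) and (2) is $-\sum_\gamma\delta_\gamma$. Therefore
$$\frac{d}{ds}\mathbb E\Phi_s=\mathbb E\Big[\Phi_s\Big(\sum_\eta\lambda_0(\Delta-\Delta^*)+\sum_\eta\lambda_1\big(\Delta-\Delta^*-\sum_\gamma A_\gamma B_\gamma\big)\Big)\Big].\tag{3}$$

Two kinds of route contribute nothing to (3).

- Suppose the body elements on $\eta$ have depths differing by less than $\ell$. Condition 2 gives at most one visit, and every $A_\gamma B_\gamma$ is zero. So $\eta$ contributes to neither sum.
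- Suppose $\eta$ is a $P$-route meeting the body in both end zones and nowhere else. Conditions 2 and 3 give exactly two visits, both on one route $\gamma$. Their values are $A_\gamma$ and $B_\gamma$, and $\Delta=(1+A_\gamma)(1+B_\gamma)-1$. So $\eta$ does not contribute to the second sum.

Every other contributing route contains two body elements whose depths differ by at least $\ell/2$. In the second sum, one of them can be taken outside the end zones. By Lemma 3.3(b), the contributing routes have mass $O(n^22^{-\ell/4})$, under $\nu_0$ in the first sum and under $\nu_1$ in the second.

Each coefficient of $\lambda_0$ or $\lambda_1$ in (3) is $O(n)$. Indeed there are $O(n)$ visits, and $\Delta=O(1)$ by Lemma 3.3(a). Also $\Phi_s=O\big(N^{O(T)}\prod_\gamma W(\gamma)\big)$. Lemmas 4.1(b) and 4.2(a), with Hölder's inequality for at most seven factors, now bound (3) by
$$O\big(n^32^{-\ell/4}N^{O(T+\kappa)}\big).$$
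This is negligible. ∎

We apply the formula to two kinds of random sample, chosen independently of the process. Let $h\le i\le n-1$.

**Sample A.** Level $i$ is not central. Fix a wire $g$ at this level, and take independent side routes $\eta_1,\eta_2$ at $g$.

**Sample B.** Level $i$ is central. Fix $e,f$ and take independent uniform trunks $\gamma,\gamma'\in\Omega(e,f)$. Let $g,g'$ be their wires at level $i$. Independently take two side routes at $g$ and two at $g'$. Let $v,v'$ be the first $\ell$ free letters of the two trunks. Let $\bar v,\bar v'$ be their last $\ell$ free letters, read leftward.

**Lemma 5.2.** *Except with negligible probability, every subfamily of the sample is tame and the following hold.*

(a) *In Sample A, $I(\eta_1)=\theta$ and $I(\eta_1,\eta_2)=\theta\,F(y_1,y_2)F(z_1,z_2)$.*

(b) *In Sample B, $I(\gamma)=\theta$ and $I(\gamma,\gamma')=F(v,v')F(\bar v,\bar v')$.*

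(c) *Adding side routes at $g$ to either family in (b) multiplies $I$ by $F(y,\dots)F(z,\dots)$. The arguments are the words $y$, respectively $z$, of $\gamma$ and the added routes. When $\gamma'$ is present, adding side routes at $g'$ multiplies $I$ by a further factor of the same form.*

The proof, a check that the sampled segments have no accidental meetings, is in Appendix 1.

The true moments and the expressions in Lemma 5.2 are $O(N^{O(T)})$ for every sample. So the exceptional samples cause only a negligible error when we average. Reversing all words gives the same conclusions for levels $n\le i\le L-h$.

## 6 The congestion bound

Fix a time $t\le T$. Let $\widehat\Lambda(g)$ be the average of $\widehat W$ over the $P$-routes through $g$, so that $\Lambda(g)\le2\widehat\Lambda(g)$. Put
$$D(g)=(\widehat\Lambda(g)-1)^2=\operatorname*{avg}_{\eta_1,\eta_2}\,(\widehat W(\eta_1)-1)(\widehat W(\eta_2)-1),$$
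the average being over two side routes at $g$.

For fixed $e,f$, let $J$ be the indicator that both are idle. Write $g_i(\gamma)$ for the wire of $\gamma$ at level $i$, and put
$$X=\operatorname*{avg}_{\gamma\in\Omega(e,f)}W(\gamma),\qquad Y_i=\operatorname*{avg}_{\gamma\in\Omega(e,f)}W(\gamma)D(g_i(\gamma)).$$

The next lemma shows that loads are concentrated away from the central levels. At a central level we do not claim this for single wires, but we do obtain it for the average $Y_i$.

**Lemma 6.1.** (a) *$\mathbb E(X-J/\theta)^2\approx0$.*

(b) *If the trunk wire $g$ is not central, then $\mathbb E\big[\mathbf 1[g\text{ idle}]\,D(g)\big]\approx0$.*

(c) *For each central level $i$ there is a nonrandom number $c_i$ with $\mathbb E(Y_i-c_iJ/\theta)^2\approx0$. Moreover $\sum_i|c_i|\le C_0$, where $C_0$ is a numerical constant independent of $K,\beta,T$.*

*Proof.* Theorem 5.1, applied to the two wires $e,f$ and to a single trunk, gives $\mathbb EJ\approx\theta^2$ and $\mathbb EX\approx\theta$. Lemmas 5.2(b) and 3.4 give $\mathbb EX^2\approx1$. Since $XJ=X$, part (a) follows.

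For (b), use Corollary 3.2(a) with Lemmas 5.2(a) and 3.4. They show that $\mathbb E\widehat\Lambda(g)^2\approx\theta$ and $\mathbb E\widehat\Lambda(g)\approx\theta$. The probability that $g$ is idle is $\theta$, and $\widehat\Lambda(g)=0$ when it is not. Expanding the square gives (b).

For (c), suppose $i\le n-1$ and put $d=n-1-i<\ell$. Let $y,z$ belong to $\gamma$, and let $y_j,z_j$ belong to its two side routes. Define
$$G=F(y,y_1,y_2)F(z,z_1,z_2)-F(y,y_1)F(z,z_1)-F(y,y_2)F(z,z_2)+1,$$
and let $c_i$ be the mean of $G$ over the side routes.

The word $y$ lies in the window of $e$, and $z$ lies in the window of $f$. The law of $(y_j,z_j)$ depends on $g$ only through its letters $a[i+1,n]$, which also lie in the window of $e$. Hence $c_i$ is the same for every $\gamma\in\Omega(e,f)$.

Given $\gamma$ and $\gamma'$, their two pairs of side routes are independent. Theorem 5.1 and Lemma 5.2 therefore give
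$$\mathbb EY_i\approx\theta c_i,\qquad \mathbb EY_i^2\approx c_i^2.$$
Since $Y_iJ=Y_i$, the first assertion follows.

To bound $c_i$, replace all but the first $d$ letters of $z_1$ and $z_2$ by fresh uniform letters. Let $G'$ be the resulting value of $G$. By Corollary 3.2(a) and Lemma 3.4, the mean of $G'$ is $1-1-1+1=0$. Also $G=G'$ unless two of $z,z_1,z_2$ agree in their first $d$ letters. This has probability at most $3\cdot2^{-d}$.

Each product in $G$ or $G'$ is at most $(1+3T)^Q$. Here $Q$ is the sum of the lengths of the six pairwise common prefixes, three among the words $y$ and three among the words $z$. By Corollary 3.2, each of these lengths is at least $j$ with probability at most $2^{(1-j)/2}$.

Since $(1+3T)^{12}<2^{1/4}$, Hölder's inequality bounds the second moments of $G$ and $G'$ by a numerical constant. The Cauchy–Schwarz inequality now gives $|c_i|=O(2^{-d/2})$, again with a numerical constant. The levels $i\ge n$ are symmetric, and summing over $d$ completes the proof. ∎

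We now fix $K>2$ so that
$$(K/2-1)^2\ge8(2C_0+1).$$

**Corollary 6.2.** *For all $e,f$ and $t\le T$, the probability that $e$ and $f$ are idle but $(e,f)$ is not good is negligible.*

*Proof.* A wire $g$ of load greater than $K$ is idle and has $D(g)>8(2C_0+1)$. For a wire that is not central, this event has negligible probability by Lemma 6.1(b). By Lemma 4.2(a) and the Cauchy–Schwarz inequality, trunks containing such a wire make a negligible expected contribution to $X$.

Apply Markov's inequality to this contribution and to the squares in Lemma 6.1(a),(c). Except with negligible probability, $J=1$ implies all of the following:

- $X\ge\frac34$;
- trunks with an overloaded wire outside the central levels contribute at most $\frac18$ to $X$;
- the sum of $Y_i$ over the central levels is at most $2C_0+1$.

By the last statement, trunks with an overloaded central wire also contribute at most $\frac18$. Hence $Z(e,f)\ge\frac12$. ∎

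**Proof of Theorem 1.1.** Fix a call $p\in P$. If its input and output are idle, let $\varepsilon_p$ be the probability that Step 1 would reject it in the current state. Otherwise let $\varepsilon_p=0$. Markov's inequality, applied to the second rule in Step 1(b), gives
$$\varepsilon_p\le(n+1)\operatorname*{avg}_{\sigma,\sigma'}W(\sigma)W(\sigma')\,\mathbf 1[(e,f)\text{ is not good}].$$
The average is over the $2^{2h}$ pairs of arms of $p$. By Corollary 6.2, Lemma 4.2(a) and Hölder's inequality, $\mathbb E\varepsilon_p$ is negligible at every time $t\le T$.

While both its terminals are idle, $p$ is routed at rate $1-\varepsilon_p$. By Lemma 4.1(a), dummy routes then take each of its terminals at rate $\varepsilon_p$. Say that $p$ *fails* if, while both terminals are idle, it is rejected or loses a terminal to a dummy route. This happens at rate at most $3\varepsilon_p$. So the probability of failure by time $T$ is negligible.

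Now fix $T$ and $\beta$ small enough. There is then an absolute constant $\alpha>0$ such that, for large $n$, each call fails with probability at most $N^{-\alpha}$. A call that does not fail is routed as soon as its clock rings.

Next we ensure that the clocks ring. Let $R=\lceil1/(1-e^{-T})\rceil$, and give the calls independent uniform numbers $U_p\in[0,1)$. Perform $R$ runs, each starting from an empty network. In run $j$, where $0\le j<R$, let the clock of $p$ first ring at time
$$-\ln\big(1-\{U_p-j/R\}\big),$$
where the braces denote fractional part.

Within one run these times are independent exponential variables of mean $1$. So each run has the law analyzed above. For every $p$, at least one of its $R$ times is less than $T$. Hence $p$ is routed in some run with probability at least $1-RN^{-\alpha}$.

Repeat the whole experiment independently $\lceil2/\alpha\rceil$ times. For large $n$, the probability that $p$ is never routed is less than $1/N$. So there is an outcome in which every call of $P$ is routed. Delete the dummy routes and keep one route for each call.

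Doing this for every class of Lemma 3.1 divides the calls into at most $R\lceil2/\alpha\rceil/\beta$ sets with wire-disjoint routes. Increasing the constant covers the finitely many remaining values of $n$. ∎

**Proof of Corollary 1.2.** A route in $S(n,L)$ is a word $axb$ in which $x$ has $L-n$ letters.

For the lower bound, let $b$ be the reversal of $a$, and put $j=\lfloor n-L/2\rfloor$. Some window contains both the last $j$ letters of $a$ and the first $j$ letters of $b$. Only $2^{n-j}$ wires at that level can be used, so the congestion is at least $2^j$.

For the upper bound, first let $L=2n-1-2r$, and put $n'=n-2r$. Sort the calls into cells by the last $r$ letters of $a$ (the row) and the first $r$ letters of $b$ (the column). Cut each cell into as few groups of at most $2^{n'}$ calls as possible. A row or column has $2^{n-r}$ calls in $2^r$ cells, so it contains at most $2^{r+1}$ groups.

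Within a group, rank the inputs with the last letter most significant, and the outputs with the first letter most significant. Write the ranks, starting from $0$, as words $a',b'$ of length $n'$ with the same conventions. Extend these pairs to a permutation and route it in $S(n',2n'-1)$ by Theorem 1.1. Use the resulting middle words $x$ for the original calls.

Consider a wire at level $i\le n-r$. It determines the row. If $i\le n'-1$, the calls of one group on this wire have input ranks in an interval of at most $2^i$ integers. They therefore have at most two values of $a'[i+1,n']$. They also share $x[1,i]$, so they use at most two wires at level $i$ of the smaller network. If $i>n'-1$, they share all of $x$, and so use at most two wires at level $n'-1$.

The congestion of our wire is thus at most $2C\cdot2^{r+1}$. Later levels are treated symmetrically.

Adding a stage with fixed settings cannot increase $c(n,L)$, which covers even $L>n$. Finally, when $L=n$, a wire at level $i$ carries at most $2^{\min(i,n-i)}$ calls. ∎

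## 7 Concluding remarks

1. Theorem 1.1 says that a bounded number of parallel copies of $S(n,2n-1)$ realize every permutation, with each call staying in one copy. Equivalently, one copy realizes it in a bounded number of rounds.

2. Our constant $C$ is large, and we have not tried to optimize it. The process fills only a small fraction of the network, mostly with dummy routes. Deciding whether congestion $1$, or even $2$, is always possible will need a different argument.

## Appendix 1: Proof of Lemma 5.2

The *cluster* of $g$ consists of its side routes, together with $\gamma$ in Sample B. The cluster of $g'$ is defined likewise. Consider the following conditions.

(i) In Sample B, $v\ne v'$ and $\bar v\ne\bar v'$.

(ii) Within each cluster, the words $y$ are distinct and the words $z$ are distinct.

(iii) No side route agrees with another member of the sample in $n-\lfloor i/2\rfloor$ consecutive positions outside the window of level $i$.

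(iv) No call agrees with one side route in $a[\ell+1,n]$ and with another side route in $b[1,n-\ell]$.

Condition (i) fails with probability at most $2^{1-\ell}$. Conditions (ii) and (iii) fail with negligible probability by Corollary 3.2. For (iv), fixing the first side route excludes at most $2^{2\ell}$ of the $\beta2^i\ge\beta2^{10\ell}$ possible calls of the second. So we may assume all four conditions.

**Claim.** *Suppose two members have a maximal interval of agreement of length at least $n-2\ell$. Then either they lie in one cluster and the interval contains the window of level $i$, or they are the two trunks and it contains the window of $e$ or $f$.*

For members of one cluster, any other maximal interval is disjoint from the window of level $i$, so (iii) excludes it. For the two trunks, any other maximal interval lies among the free letters and is too short.

It remains to consider a side route and a member of the other cluster. The window of level $i$ contains all the free letters, and there these members agree with their respective trunks. By (i), a long interval of agreement contains at most $h+2\ell$ positions of this window. It thus contains at least $n-h-4\ell$ consecutive positions outside the window, contrary to (iii). This proves the claim.

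Two members with wires at a common switch agree in $n-1$ consecutive positions. By the claim, (i) and (ii), members therefore meet only as follows. Those of one cluster run together around level $i$ and separate within $\ell$ stages on each side. The two trunks separate within $\ell$ stages after $e$ and rejoin within $\ell$ stages before $f$.

At any such switch, all members present share the incoming wire or all share the outgoing wire. This gives condition 1 of tameness. It also shows that side routes do not meet in the end zones, which together with (iv) gives condition 3.

For condition 2, let a route $\eta$ contain an element of one member and a later element of another, with depths differing by less than $\ell$. Their windows overlap in at least $n-2\ell$ positions. By the claim, the two members agree on an interval $H$ of length at least $n$ containing this overlap.

On the union of the two windows, $\eta$ agrees with the first member up to the end of $H$. It agrees with the second from the beginning of $H$. So every stretch of at most $n+1$ letters there agrees with one of the two members. Hence all intervening wires and switches are in the body. When both elements belong to one member, the conclusion is immediate. These arguments apply to every subfamily.

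Finally, a single segment has $\chi=1$ and $I=\theta$. Adding the second trunk raises $\chi$ to $2$ and creates two forks. Adding a side route to a nonempty cluster raises $\chi$ by $2$ and creates two forks.

The shared stretches are described by the prefix trees of the words $y$, of the words $z$, of $v,v'$, and of $\bar v,\bar v'$. A node with two children corresponds to a fork. A node with one child, through which $m$ words pass, corresponds to a plain switch of multiplicity $m$. All remaining switches contribute $\psi_1=1$. Comparing the definitions of $I$ and $F$ gives (a), (b) and (c). ∎

## Appendix 2: Glossary of notation

- $P$: one class of Lemma 3.1, containing a fraction $\beta$ of the calls.
- $W$, $u$: the weight of a segment and its random-walk probability.
- $\Lambda(g)$: the average weight of the $P$-routes through $g$.
- $Z(e,f)$: the average weight of the trunks from $e$ to $f$, counting those that are not light as zero.
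- $\lambda_1$, $\lambda_0$: the rates of real and dummy routes.
- $\nu_1$, $\nu_0$: fixed measures used to bound these rates.
- $\delta_\gamma$, $\widehat W$: the correction for meetings in both end zones, and the corrected weight.
- $\theta=e^{-t}$: the probability that a wire is idle at time $t$.
- $I(\Gamma)$, $F$: the moment of a tame family, and its factor on a prefix tree.
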